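\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{OtherThm}{Theorem}
\renewcommand\theOtherThm{\Alph{OtherThm}}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\HH{{\mathbb H}}
\def\Rs{{}^*\R}
\def\Ran{\R_{\mathrm{an}}}
\def\Rae{\R_{\mathrm{an,exp}}}
\def\RPV{\R_{\mathrm{PV}}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\def\hO{\widehat{\mathcal O}}
\def\hQ{\widehat{\mathcal Q}}
\def\hH{\widehat{\mathcal H}}
\def\fs{{\mathfrak s}}
\def\fp{{\mathfrak p}}
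\def\fm{{\mathfrak m}}
\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}
\def\ft{{\mathfrak t}}
\def\e{\varepsilon}
\def\f{\varphi}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\GL{\operatorname{GL}}
\def\diag{\operatorname{diag}}
\def\supp{\operatorname{supp}}
\def\Frac{\operatorname{Frac}}
\def\gen#1{\langle #1\rangle}

\begin{document}

\title[Tameness of Picard--Vessiot fields]
{Tameness of Picard--Vessiot fields with irregular singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of integrable linear systems with rational or
subanalytic coefficients, in any number of variables and with arbitrary
singularities, factor piecewise into a diagonal matrix of elementary
oscillations and a matrix definable in one fixed o-minimal structure. This
gives bounds for the number of zeros that are uniform under confluence of
irregular singular points. It also gives a necessary and sufficient spectral
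condition for the solutions to be definable in an o-minimal structure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Integrable systems, exponents, phases}
Let $M\subset\R^m$ be a connected and simply connected real analytic manifold,
and $\Omega$ an $n\times n$ matrix of complex-valued analytic $1$-forms on $M$.
Consider the integrable linear system
\begin{equation}\label{ls}
  dY=\Omega Y,\qquad d\Omega=\Omega\wedge\Omega,
\end{equation}
and a fundamental solution $Y\colon M\to\GL_n(\C)$. We assume that $M$ and
$\Omega$ are \emph{subanalytic}, which always means definable in the real field
with restricted analytic functions $\Ran$. The basic example is an integrable
system with rational coefficients on $\C^p$. The complement of its polar locus
splits into finitely many semialgebraic cells, and each cell can be taken as
$M$. Nothing is assumed about the order of the poles or about the monodromy.

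An expansion of the real field is \emph{o-minimal} if every definable subset of
$\R$ is a finite union of points and intervals. The number of connected
components is then bounded in every definable family of sets. This is the
qualitative, multidimensional form of the ``quasialgebraicity'' studied by
Novikov and Yakovenko \cite{NY}. The expansion $\Rae$ of $\Ran$ by the real
exponential is o-minimal \cite{DM,DMM}. A complex-valued function is called
definable if its real and imaginary parts are.

There is an evident obstruction to the definability of $Y$. Restrict \eqref{ls}
to a subanalytic arc $\gamma\colon(0,\e)\to M$, which may tend to the boundary
of $M$ or to infinity. By the Hukuhara--Turrittin theorem, the formal solutions
at $s=0$ are combinations of Puiseux series, powers of $\log s$, and
exponentials of the \emph{formal exponents}
\begin{equation}\label{exponents}
  q(s)+\beta\log s,\qquad q\in s^{-1/r}\C[s^{-1/r}],\quad \beta\in\C .
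\end{equation}
A non-real exponent forces oscillation. In several variables the imaginary
parts of the exponents are functions of the following kind.

\begin{Def}
A \emph{phase} on a subanalytic set $B$ is a function $\psi+\sum_k b_k\log a_k$,
where the sum is finite, $b_k\in\R$, and $\psi$ and $a_k>0$ are real
subanalytic functions on $B$. A \emph{piece} is a subset of $B$ defined by
finitely many inequalities $\theta>0$, with $\theta$ a phase.
\end{Def}

\subsection{Principal result}
We prove that the phases are the only obstruction.

\begin{Thm}[main]\label{thm:main}
There is an o-minimal expansion $\RPV$ of $\Rae$ with the following property.
For every system \eqref{ls}, the manifold $M$ is a finite union of pieces, on
each of which
\begin{equation}\label{fact}
  Y(x)=A(x)\,\diag\bigl(e^{i\theta_1(x)},\dots,e^{i\theta_n(x)}\bigr)\,C .
\end{equation}
Here $C$ is a constant matrix, $\theta_1,\dots,\theta_n$ are phases, and the
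matrix function $A$ is definable in $\RPV$.
\end{Thm}

Along any subanalytic arc in a piece, the phases $\theta_j$ differ by bounded
terms from the imaginary parts of the formal exponents \eqref{exponents}. The
structure $\RPV$ does not depend on the system. The factors $A$ of different
systems may therefore be composed with each other and with the real
exponential, used to define implicit functions, and so on, without any loss of
finiteness.

\subsection{Counting zeros}
Fix a decomposition \eqref{fact}. For $X\subset M$ let $T(X)\le\infty$ be the
largest oscillation, $\sup-\inf$, of one of the phases $\theta_j$ on the
intersection of $X$ with the corresponding piece.

\begin{Thm}\label{thm:bezout}
Fix a system \eqref{ls}, a degree $D$, and a subanalytic family of sets
$X_\lambda\subset M$ of dimension at most $e$. There is a number $N$ with the
following property. For every $\lambda$, and every collection of polynomials of
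degree at most $D$ in $x$ and the entries of $Y$ and $\overline Y$, their
common zero set in $X_\lambda$ has at most $N\,(1+T(X_\lambda))^e$ connected
components.
\end{Thm}

The equations $\sin x_1=\dots=\sin x_e=0$ show that the power $e$ is optimal.
The bound involves neither the real parts of the exponents nor the distance to
the singular locus. For zeros in triangles, the setting of \cite{NY}, it is
linear.

\begin{Cor}\label{cor:triangle}
Consider an integrable system with rational coefficients in
$(t,\lambda)\in\C\times\C^p$. Define $T$ using the phases of all cells of a
decomposition of the nonsingular locus. For each $D$ there is a number $N$ such
that, for every $\lambda$ and every closed triangle
$\Delta\subset\C\times\{\lambda\}$ without singular points, any polynomial of
degree at most $D$ in $t$ and the entries of $Y$ has at most
$N\,(1+T(\partial\Delta))$ isolated zeros inside $\Delta$.
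\end{Cor}

Here $N$ does not depend on $\lambda$, although singular points of any
Poincar\'e rank may collide as $\lambda$ varies.

\subsection{The spectral condition}
Theorem~\ref{thm:main} also determines which systems have definable solutions,
and shows that no further solution can be added to $\RPV$.

\begin{Thm}\label{thm:spec}
For a system \eqref{ls} the following conditions are equivalent.
\begin{enumerate}
\item $Y$ is definable in some o-minimal expansion of $\Ran$.
\item $Y$ is definable in $\RPV$.
\item Along every subanalytic arc in $M$, all formal exponents
\eqref{exponents} have real coefficients.
\end{enumerate}
Moreover, each vector solution $y=Yc$ of any system \eqref{ls} either is
definable in $\RPV$, or defines the set $\Z$ together with $\RPV$.
\end{Thm}

\subsection{The Euler equation}
The difficulty is already visible in the equation $w'=w-1/z$. Its solution
$w(z)=\int_0^\infty e^{-t}(t+z)^{-1}dt$ has a divergent asymptotic series at
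infinity. Near the negative axis, the continuations of $w$ from above and from
below have the same series and differ by $2\pi i\,e^z$. This difference is
exponentially small, but no o-minimal structure contains both continuations on
a set where $\Im z$ is unbounded.

So the existence of asymptotic expansions does not suffice, and the factors $A$
of all systems must be chosen coherently. Our construction takes the first
continuation where $\Im z\to+\infty$, the second where $\Im z\to-\infty$, and
their mean where $\Im z$ is bounded. The hard regions are the intermediate
ones, such as $1\ll\Im z\ll|\Re z|$. In several variables they come with
arbitrarily many different scales.

\subsection{Earlier work}
For \emph{regular} singularities, resolution of singularities reduces solutions
to convergent series, powers and logarithms. This underlies the finiteness
theorem of Varchenko and Khovanski\u\i\ for Abelian integrals \cite{Va,Kh}.
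Novikov and Yakovenko \cite{NY} obtained computable bounds, uniform under
confluence, for Fuchsian systems with a spectral condition on the monodromy.
For regular quasiunipotent integrable systems, explicit bounds were found in
\cite{BNY}, and effective o-minimality was proved by Binyamini \cite{Bi}.
Bakker and Mullane \cite{BaMu} and Esnault and Kerz \cite{EK} showed that flat
sections of an algebraic connection are definable in $\Rae$ exactly when it is
regular and its local monodromy eigenvalues have modulus one. This is what
condition (3) of Theorem~\ref{thm:spec} becomes when arcs may approach the
polar divisor in all complex directions.

For \emph{irregular} singularities, the closest results known to us are the
following. Van den Dries and Speissegger \cite{DS} constructed an o-minimal
structure from series that are multisummable in the real direction; Padgett and
Speissegger \cite{PS} studied the complex domains on which such sums are
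definable. That construction excludes the singular directions of summation.
Rolin, Sanz and Sch\"afke \cite{RSS} treated single solutions of ordinary
equations, possibly nonlinear, under nondegeneracy assumptions on the Stokes
phenomenon. They also showed that different solutions can generate incompatible
structures. For polynomials in exponentials and sines, bounds in terms of the
range of the phases go back to Khovanski\u\i\ \cite{Kh}.

Our results have two limitations. The constants $N$ are not explicit, unlike
those of \cite{NY,BNY,Bi}. Also, as in \cite{BNY}, the system must be
integrable with respect to the parameters.

\section{Germs, charts and frequencies}

\subsection{Strategy}
By a theorem of Lion \cite{Li}, based on Wilkie's theorem of the complement
\cite{W99}, it is enough to prove that square systems of equations have
finitely many nondegenerate solutions. Equivalently, they have no nonstandard
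nondegenerate solution. We therefore work at one nonstandard point at a time.

In \S\ref{sec:sect} and \S\ref{sec:sum} we attach to such a point a summation
operator, which maps formal solutions isomorphically to true ones. It applies
to all systems at once and is compatible with substitutions. It defines the
\emph{amplitudes}, which are the new functions of $\RPV$. The operator combines
\'Ecalle's median summation \cite{Ec} with an ordered factorization of the
Stokes automorphism, of the kind used in wall-crossing formulas \cite{KS}.

The core of the proof is \S\ref{sec:formal}. There we show that the
\emph{values} of an amplitude at the point obey the same relations as its
divergent Taylor series. The proof is an induction on the number of scales. At
each step an Ax--Schanuel type lemma shows that all relations visible at the
given scale follow from a nondegenerate set of relations, which can be solved
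exactly. The proof of that lemma adapts the method of Bl\'azquez-Sanz, Casale,
Freitag and Nagloo \cite{BCFN}. Functional transcendence was used to obtain
o-minimality, in a different way, in \cite{RSS}.

In \S\ref{sec:proof} the formal series supply a vector in the kernel of the
Jacobian matrix. Exponentials are handled there by a count of valuations in the
manner of Wilkie \cite{W96}. The idea of moving an escaping isolated zero along
a free scale also appears in the preprint \cite{OAI} on limit cycles; none of
its results is used here.

\subsection{Points and germs}
Fix an ultrapower $\Rs$ of $\R$ in which every family of subsets of $\R^m$ with
the finite intersection property has a common point. Sets and functions are
standard, and are extended to $\Rs$ without change of notation. The words
\emph{finite}, \emph{infinite} and \emph{infinitesimal}, applied to numbers,
compare them with $\R$. A \emph{model} is an elementary extension of $\Ran$.

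For a tuple $\xi$ in a model, $\gen\xi$ is the field of values at $\xi$ of
subanalytic functions. If $\xi$ has finite length, we call $K=\gen\xi$
\emph{finitely generated}. Then $\xi$ contains a \emph{basis}, that is, a
generating tuple $y\in K^d$ which lies in no subanalytic set of dimension less
than $d$. A \emph{germ} over $K$ is a complex-valued analytic function on an
open subanalytic set containing $y$, considered up to restriction. Two bases
differ by a subanalytic diffeomorphism, so the choice of $y$ is immaterial.

Subanalytic germs are determined by their values. They form the algebraically
closed field $F=K[i]$, with the derivations $\partial/\partial y_j$ and the
constants $\C$. Other germs must be distinguished from their values. A germ is
\emph{holonomic} if its derivatives span a finite-dimensional space over $F$.
Equivalently, it is a component of a solution of an integrable system over $F$.
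The ring of holonomic germs is denoted by $\cH$.

\subsection{Charts}
A \emph{chart} of $K$ is a basis $u=(u_1,\dots,u_d)$ of positive
infinitesimals. Its \emph{orthant} is the box $(0,\e)^d$ with a sufficiently
small real $\e$. Its \emph{rays} are the arcs $u=cs$ with $c\in\R_{>0}^d$. We
write $[1/u]$ for localization at $u_1\cdots u_d$. An element of $F$ is
\emph{monomial} in $u$ if it equals $u^m$ times a unit of $\C\{u\}$, where
$m\in\N^d$ or $-m\in\N^d$. A chart $v$ is \emph{finer} than $u$ if all $u_i$
are monomial in $v$.

\begin{Lem}\label{lem:chart}
Let $B\subset\C^N$ be a subanalytic set containing $a\in F^N$. In some chart,
and in all finer ones, the nonzero components of $a$ are monomial and the map
$u\mapsto a$ sends the orthant into $B$.
\end{Lem}

\begin{proof}
We may invert the infinite components. A convergent series $b$ is monomial if
$|b|^2$ is, since $\C\{u\}$ is factorial. So we may assume that $a$ is real and
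finite and generates $K$, and that $B$ is bounded and has dimension $d$. We use
Hironaka's theorems in the form \cite[Theorems 0.1, 0.2, 4.4]{BiMi}. Uniformize
the closure of $B$ by a compact analytic manifold of dimension $d$. Transform
the preimage of $B$ into a union of quadrants. Then transform the coordinates
and the components of $a$ to normal crossings. At each step the point lifts to
a compact set. Its local coordinates, centered at its standard part and taken
with suitable signs, are $d$ infinitesimals generating a field that contains
$K$. Hence they form a chart of $K$.
\end{proof}

In particular, any two charts have a common refinement, and $F$ is the union of
the rings $\C\{u\}[1/u]$.

\subsection{Formal series and exponents}
A refinement has nonzero Jacobian, so it acts injectively on formal series. Let
$\hO\supset F$ be the union of the rings $\C[[u]][1/u]$ over all charts.

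\begin{Lem}\label{lem:prim}
If $a\in\Frac\hO$ and either $da$ or $da/a$ has coefficients in $F$, then
$a\in F$.
\end{Lem}

\begin{proof}
In a fine chart these coefficients lie in $\C\{u\}[1/u]$. A pole of $a$ along
an irreducible formal hypersurface is a pole of $da$. A zero or pole of $a$ is
a pole of $da/a$. In the first case, therefore, $a\in\C[[u]][1/u]$, and termwise
integration shows that $a$ converges. In the second case $a=u^mb$ with a formal
unit $b$, and the first case applies to $\log b$.
\end{proof}

An \emph{exponent} is a germ $\Lambda=q+\sum\beta_k\log a_k$ with $q\in F$,
$\beta_k\in\C$ and $0<a_k\in K$. Let $\cE$ be the $F$-algebra generated by all
germs $e^\Lambda$ and $\log a$. By the Kolchin--Ostrowski theorem, $\cE$ is
graded by the exponents modulo those with $e^\Lambda\in F$. The component of
$\Lambda$ is $e^\Lambda$ times a polynomial ring over $F$ in logarithms. The
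class of $\Lambda$ determines $q$ up to a finite term.

The constants of the differential ring $\hO\otimes_F\cE$ are $\C$. Indeed, let
$e^\Lambda P$ be a nonzero homogeneous constant, where $P$ is a polynomial in
logarithms over $\hO$. The coefficient $a$ of a monomial of top degree satisfies
$da/a=-d\Lambda$. By Lemma~\ref{lem:prim}, $a\in F$, so we may take
$\Lambda=0$. By descending induction on the degree, the same lemma puts all
coefficients of $P$ in $F$.

\begin{Def}
Let $K\subset\Rs$. The \emph{frequency} of an exponent $\Lambda$ is the value of
$\Im\Lambda$ in the ordered group $\Rs/\{\text{finite numbers}\}$.
\end{Def}

A continuous argument of a subanalytic function is bounded on a cell. Hence the
frequency depends only on the class of $\Lambda$, and it defines a grading of
$\hO\otimes_F\cE$ which the derivations preserve.

\section{Sectorial solutions}\label{sec:sect}

In this section and the next, all finitely generated fields lie in $\Rs$.

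\subsection{Normal forms}
Let $\cS$ be the sheaf on the torus of directions $\f\in(\R/2\pi\Z)^d$ whose
stalk consists of the holomorphic functions on polysectors
$\{0<|u_i|<\e,\ |\arg u_i-\f_i|<\e\}$ with every derivative bounded. These
functions extend smoothly to the faces $u_i=0$ and have Taylor series at the
vertex.

We use the resolution of turning points of Kedlaya \cite[\S8.2]{Ke} and
Mochizuki \cite{Mo}, together with the sectorial lifting theorem of Majima,
Sabbah and Mochizuki; see \cite[Chapters 11, 12]{Sa}.

\begin{OtherThm}\label{thm:KM}
An integrable system with coefficients meromorphic near $0\in\C^d$ has the
following form on a proper modification $Z$ of a neighborhood of $0$. Near each
point of $Z$ the poles lie on coordinate hyperplanes. After extracting roots of
the coordinates, there is a formal fundamental solution $\widehat G\Phi$ with
$\widehat G\in\GL_n(\C[[z]][1/z])$ and
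\begin{equation}\label{Phi}
  \Phi=\bigoplus_j e^{q_j}z_1^{A_{j1}}\cdots z_d^{A_{jd}},
  \qquad q_j\in\C\{z\}[1/z],
\end{equation}
where $A_{j1},\dots,A_{jd}$ are commuting constant matrices. In every direction
there is a true fundamental solution $G\Phi$, where $G\in\GL_n(\cS[1/z])$ has
the expansion $\widehat G$.
\end{OtherThm}

\begin{Lem}\label{lem:nf}
Every integrable system over $F$ has solutions as in Theorem~\ref{thm:KM}, with
$z$ replaced by a chart $u$ of $K$, such that in addition\textup:
\begin{enumerate}
\item $A_{ji}$ has a single eigenvalue $\beta_{ji}$, and no difference
$\beta_{ji}-\beta_{ki}$ is a nonzero integer\textup;
\item each nonzero $q_j-q_k$ equals $c_{jk}u^{-m_{jk}}(1+O(u))$ with
$c_{jk}\ne0$ and $0\ne m_{jk}\in\N^d$\textup;
\item the vectors $m_{jk}$ are totally ordered componentwise.
\end{enumerate}
\end{Lem}

\begin{proof}
In a first chart the coefficients are meromorphic, and Theorem~\ref{thm:KM}
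applies. This chart, regarded as a point, lies on no proper analytic subset. So
it lifts to a point of $Z$ infinitely close to a standard one. The ramified
coordinates $z_i$ of the lift belong to $F$, and so do the $q_j$. Choose a finer
chart $u$ in which the $z_i$, the nonzero $q_j-q_k$ and their ratios are
monomial. The holomorphic map $u\mapsto z$ sends small polysectors into small
polysectors, so we can substitute it. Split the blocks into joint generalized
eigenspaces. Finally, absorb into $G$ the units, suitable integer powers of
$u$, and the exponentials of the finite differences $q_j-q_k$.
\end{proof}

We fix such a normal form and put $\Lambda_j=q_j+\sum_i\beta_{ji}\log u_i$. Let
$\cG$ be the sheaf of all matrices $G$ provided by it.

\subsection{Stokes matrices}\label{sec:stokes}
The sheaf $\cG$ is a right torsor under the sheaf $\cU$ of matrices
$J=\Phi C\Phi^{-1}$, with $C$ constant, that have entries in $\cS[1/u]$ and
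expansion $1$. Say that a pair $(j,k)$ with $q_j\ne q_k$ \emph{decays} in the
direction $\f$ if $\Re\bigl(c_{jk}e^{-i\gen{m_{jk},\f}}\bigr)<0$. Inspecting the
blocks of $J$, we find the following conditions for $J\in\cU_\f$.
\begin{itemize}
\item If $q_j=q_k$, then $C_{jk}=\delta_{jk}$.
\item If $q_j\ne q_k$, then $C_{jk}=0$ unless $(j,k)$ decays.
\item If $(j,k)$ decays, then $A_{ji}C_{jk}=C_{jk}A_{ki}$ for
$i\notin\supp m_{jk}$.
\end{itemize}
The last condition follows from Lemma~\ref{lem:nf}(1), because the block must
have a Laurent expansion in $u_i$. It says that the powers and logarithms in
$J_{jk}$ involve only the variables in $\supp m_{jk}$. Such a block and each of
its derivatives is therefore $O(\exp(-c|u^{-m_{jk}}|))$ with $c>0$.

In particular, $\cU\subset\GL_n(\cS)$. By compactness of the torus, after
moving a scalar monomial from $\Phi$ to $G$, all sections of $\cG$ have entries
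in $\cS$. We assume this from now on.

Decay in a given direction is a strict partial order. If $(j,k)$ and $(k,l)$
decay, their leading terms cannot cancel, so $m_{jl}=\max(m_{jk},m_{kl})$. Call
$(j,k)$ \emph{active} if it decays at $\f=0$ and $\beta_{ji}=\beta_{ki}$ for
$i\notin\supp m_{jk}$. This relation is transitive, and the off-diagonal blocks
of $J\in\cU_0$ occur only at active pairs.

We shall repeatedly use \emph{triangular factorization}. Suppose that the pairs
of a strict partial order are divided into transitive classes. Then every
unipotent block matrix $J$ supported on the order is uniquely a product, in any
prescribed sequence, of unipotent matrices supported on the classes. The blocks
of the factors are found by induction on the length of the longest chain from
$j$ to $k$. They are sums of products $\pm J_{jl}J_{ll'}\cdots J_{l''k}$. In
particular, the factors of a section of $\cU$ lie in $\cU$.

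\subsection{Upper and lower sums}
For a moment let $d=1$, with the coordinate $s$. Let $\cS^k\subset\cS$ be the
subsheaf of functions that are locally $O(\exp(-c|s|^{-k}))$ for some $c>0$.

\begin{Def}
Let $I\subset[-\pi/2,\pi/2]$ be a closed interval containing $0$. A function
$h\in\cS_0[1/s]$ is \emph{$I$-regular} if, for every integer $k\ge0$, its class
extends to a section of $\cS[1/s]/\cS^{k+1}$ over the arc $I/k$. For $k=0$ this
arc is the whole circle. The function $h$ is an \emph{upper sum} if it is
$[0,\pi/2]$-regular and $[-a,0]$-regular for all $0<a<\pi/2$. \emph{Lower sums}
are defined symmetrically.
\end{Def}

For each $I$, the $I$-regular functions form a ring containing the convergent
Laurent series. Upper and lower sums are the lateral multisums of Malgrange and
Ramis.

\begin{OtherThm}[{\cite{MR}; see also \cite[Chapter 7]{vdPS}}]\label{thm:MR}
An upper or lower sum with zero asymptotic expansion vanishes.
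\end{OtherThm}

To match the formulations, note that sections of these quotient sheaves have
unique continuation along arcs, by the two-constants theorem. The section with
$k=0$ vanishes by the Ramis--Sibuya theorem. The section with $k\ge1$ extends to
an arc longer than $\pi/k$, so it vanishes by induction and the relative Watson
lemma. For large $k$ the ordinary Watson lemma gives $h=0$.

We return to arbitrary $d$. The next lemma is proved in
Appendix~\ref{app:frames}.

\begin{Lem}\label{lem:frames}
There are $G_+,G_-\in\cG_0$ and $\e>0$ with the following property. Let $\gamma$
be an arc in the closed orthant $[0,\e]^d$ that is analytic at $s=0$. Then every
partial derivative of $G_+$ restricts to a $[0,\pi/2]$-regular matrix on
$\gamma$, and every partial derivative of $G_-$ to a $[-\pi/2,0]$-regular one.
\end{Lem}

The arc may lie in a face and need not start at the vertex. Define
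$J\in\cU_0$ by
\begin{equation}\label{J}
  G_+=G_-J .
\end{equation}
We take $\e<1$ so small that $\Re\bigl(u^{m_{jk}}(q_j-q_k)\bigr)<0$ on
$[0,\e]^d$ for all active pairs.

\subsection{Substitutions}
Let $K'$ be another finitely generated field, and let $\eta\in K'^d$ lie in
$[0,\e]^d$. Objects attached to $K'$ carry a prime. In a fine chart $v$ of $K'$,
the point $\eta$ is an analytic map $\pi(v)$ from the orthant to $[0,\e]^d$. For
a matrix $P$ with entries in $\cS_0$, defined on this box, put
\[
  P^\eta=\sum_\alpha\,(\partial^\alpha P\circ\pi)\,\frac{z^\alpha}{\alpha!}\,,
\]
where $z$ is an auxiliary formal variable. The map $P\mapsto P^\eta$ is
multiplicative. The coefficients of $P^\eta$ are germs over $K'$, and all
statements about $P^\eta$ refer to each coefficient. Their Taylor series at
$v=0$ form $\widehat P^\eta$.

\begin{Lem}\label{lem:holonomic}
For $G\in\cG_0$, the entries of all coefficients of $G^\eta$ span a
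finite-dimensional space over $F'$. The same holds for $\widehat G^\eta$.
\end{Lem}

\begin{proof}
The matrix $G$ satisfies the meromorphic system
$dG=\Omega G-G\,d\Phi\,\Phi^{-1}$. Meromorphic connections are holonomic
$\cD$-modules, and inverse images of holonomic modules are holonomic \cite{Ka}.
Hence the entries of $G$ generate a holonomic module $\mathcal N$ at $\pi(0)$,
and $\C\{v\}\otimes\mathcal N$ has finite rank over $\C\{v\}$. The elements of
$\mathcal N$ are continuous on the closed orthant. Thus
$\C\{v\}\otimes\mathcal N$ maps onto the $\C\{v\}$-span of the entries in
question. Linear relations pass to Taylor series.
\end{proof}

An active pair \emph{survives} at $\eta$ if $\eta_i\ne0$ for all
$i\in\supp m_{jk}$. In that case $(\Lambda_j-\Lambda_k)\circ\pi$ is an exponent
over $K'$, and the block $J_{jk}^\eta$ lies in the corresponding component of
$\cE'$. We call its frequency the frequency of the pair at $\eta$. The blocks of
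the other pairs vanish.

\begin{Lem}\label{lem:lateral}
We have $G_\pm^\eta=P_\pm J_\pm$, where\textup:
\begin{enumerate}
\item on each ray of each sufficiently fine chart, $P_+$ is an upper sum and
$P_-$ is a lower sum, with the expansions given by $\widehat G_\pm^\eta$\textup;
\item $J_\pm$ has entries in $\cE'$, all frequencies in $J_+-1$ are negative,
and all frequencies in $J_--1$ are positive.
\end{enumerate}
\end{Lem}

\begin{proof}
For a surviving pair, $(q_j-q_k)\circ\pi=c\,v^{-\mu}(1+O(v))$ with $\Re c<0$.
Divide the surviving pairs into two classes. The first consists of those with
$\mu\ne0$ and $\Im c<0$, and the second of all the others. Leading terms cannot
cancel, so both classes are transitive. They do not change when $v$ is refined.
Factor $J^\eta=LJ_+$, with $J_+$ supported on the first class and $L$ on the
second, and put
\[
  P_+=G_+^\eta J_+^{-1}=G_-^\eta L .
\]

A block of the first class is exponentially small on a ray in all directions
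with $|\mu|\arg s\in[0,\pi/2]$. It is thus $[0,\pi/2]$-regular: its class is
zero for $k<|\mu|$, and it is a section of $\cS$ over the required arc for
$k\ge|\mu|$. In the same way, a block of the second class with $\mu\ne0$ is
$[-a,0]$-regular for $a<\pi/2$. A block with $\mu=0$ is holomorphic at $v=0$. By
Lemma~\ref{lem:frames}, the two expressions for $P_+$ show that it is an upper
sum. Its expansion is that of $G_+^\eta$.

For a pair of the first class, $\Im(q_j-q_k)(\eta)$ is negative and comparable
with the infinite number $\eta^{-m_{jk}}$. This number dominates $\log\eta_i$
for $i\in\supp m_{jk}$, so the frequency is negative. The argument for $G_-$ is
symmetric.
\end{proof}

\section{Summation at a point}\label{sec:sum}

\subsection{Lateral summation}
Let $\hQ\subset\hO$ be the ring of series whose derivatives span a
finite-dimensional space over $F$. Put $\hH=\hQ\otimes_F\cE$. Since the
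constants are $\C$, the solutions in $\hH$ of a system over $F$ are exactly the
vectors $\widehat G\Phi c$ with $c\in\C^n$. Every element of $\hH$ is a
component of such a vector.

\begin{Prop}\label{prop:lateral}
There are isomorphisms of differential $\cE$-algebras $S_\pm\colon\hH\to\cH$
with the following property. For $\hat g\in\hQ$, the germ $S_+\hat g$ is the
only one whose restriction to each ray of each sufficiently fine chart is an
upper sum with the expansion given by $\hat g$. The same holds for $S_-$ and
lower sums.
\end{Prop}

\begin{proof}
Uniqueness follows from Theorem~\ref{thm:MR} and analytic continuation along
the rays. For existence, write $\hat g$ as a component of a solution
$\widehat G\Phi c$ with entries in $\hO$. Then $\Phi c$ has entries in
$\hO\cap\cE=F$. Apply Lemma~\ref{lem:lateral} with $K'=K$, $\eta=u$ and $z=0$.
It gives $P_+\in\cG_0$, and the corresponding component of $P_+\Phi c$ is the
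required germ. The vectors $\widehat G\Phi c$ and $P_+\Phi c$ solve the same
system, so $S_+$ commutes with derivations. By uniqueness it is a homomorphism
of $F$-algebras. Extend it $\cE$-linearly. For every system it maps the formal
fundamental solution $\widehat G\Phi$ to the true one $P_+\Phi$, so it is
bijective.
\end{proof}

\subsection{Factorization of the Stokes automorphism}
Consider the automorphism $\fs=S_-^{-1}S_+$ of $\hH$. The space of formal
solutions of a system is graded by exponents. Since $P_+$ and $P_-$ differ by an
element of $\cU_0$, the action of $\fs$ on this space is unipotent, and
triangular for the order given by $\Re q$ modulo finite numbers. Triangular
factorization gives
\begin{equation}\label{sfact}
  \fs=\fs'\fs_0\fs'',
\end{equation}
where $\fs'-1$ strictly increases the frequency, $\fs_0$ preserves it, and
$\fs''-1$ strictly decreases it.

The factors are universal polynomials in the homogeneous components of $\fs$,
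so they commute with morphisms of systems. By uniqueness they are compatible
with tensor products. Hence they are automorphisms of the differential
$\cE$-algebra $\hH$. The same is true of the powers
$\fs_0^{\,t}=\exp(t\log\fs_0)$. Define
\begin{equation}\label{S}
  S=S_-\,\fs'\fs_0^{1/2}=S_+\,(\fs'')^{-1}\fs_0^{-1/2}\colon\ \hH\to\cH .
\end{equation}
This is an isomorphism of differential $\cE$-algebras. Complex conjugation
exchanges $S_+$ with $S_-$ and reverses frequencies. By uniqueness of the
factorization, it exchanges the two expressions in \eqref{S}. Thus $S$ commutes
with conjugation.

\begin{Def}
A holonomic germ $f$ is \emph{non-oscillating} if $S^{-1}f$ has frequency zero.
\end{Def}

Non-oscillating germs form a differential $F$-algebra, stable under
conjugation. We use the letters $S$, $S_\pm$, $\fs$ over every field $K$.

\subsection{Amplitudes}
We now treat the matrix \eqref{J} in the same way. Factor $J=J'J_0J''$, where
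the factors are supported on the active pairs for which $\Lambda_j-\Lambda_k$
has positive, zero and negative frequency over $K$, respectively.

\begin{Def}
The \emph{amplitude} of the system is
\begin{equation}\label{G}
  G=G_-J'J_0^{1/2}=G_+(J'')^{-1}J_0^{-1/2}\in\cG_0 .
\end{equation}
Its \emph{domain} $U\subset(0,\e)^d$ is defined by the inequalities
\[
  \Im(\Lambda_j-\Lambda_k)>0,\qquad |\Im(\Lambda_j-\Lambda_k)|<C_0,\qquad
  \Im(\Lambda_j-\Lambda_k)<0
\]
for the pairs of the three classes, respectively. The real number $C_0$ is
chosen so large that $U$ contains the point $u\in K^d$.
\end{Def}

The amplitude is smooth on the whole closed orthant, and $G\Phi$ is a
fundamental solution.

\begin{Prop}\label{prop:amp}
Let $K'\subset\Rs$ be finitely generated and $\eta\in K'^d$.
\begin{enumerate}
\item If $\eta\in U$, then $G^\eta$ is non-oscillating over $K'$.
\item Suppose that the coordinates of $\eta$ are nonnegative and infinitesimal,
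and that each surviving pair has the same frequency at $\eta$ as at $u$. Then
$G^\eta=S\widehat G^\eta$. In particular, $G=S\widehat G$ over $K$.
\end{enumerate}
\end{Prop}

\begin{proof}
We work over $K'$ and omit the superscript $\eta$. By
Lemmas~\ref{lem:holonomic} and~\ref{lem:lateral},
$S_\pm^{-1}G_\pm=\widehat G_\pm J_\pm$. Formulas \eqref{S} and \eqref{G} give
\[
  S^{-1}G=\fs_0^{1/2}\fs''\bigl(\widehat G_+J_+(J'')^{-1}J_0^{-1/2}\bigr)
  =\fs_0^{-1/2}(\fs')^{-1}\bigl(\widehat G_-J_-J'J_0^{1/2}\bigr).
\]
In both cases of the proposition, the frequencies in $J'$ are nonnegative, those
in $J_0$ are zero, and those in $J''$ are nonpositive. So the first expression
has no positive frequencies and the second has no negative ones. This proves
(1).

In case (2) we have $\widehat G_+=\widehat G_-=\widehat G$, and the frequencies
in $J'-1$ and $J''-1$ are nonzero. Taking the components of frequency zero, we
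obtain
\[
  S^{-1}G=(\fs_0^{1/2}\widehat G)\,J_0^{-1/2}
         =(\fs_0^{-1/2}\widehat G)\,J_0^{1/2}.
\]
Hence $\fs_0\widehat G=\widehat GJ_0$, and $\fs_0^{\,t}\widehat G=\widehat GJ_0^t$
for all integers $t$. Each coefficient of both sides is a polynomial in $t$, so
the identity holds for $t=1/2$. It gives $S^{-1}G=\widehat G$.
\end{proof}

\section{Passage to formal series}\label{sec:formal}

\subsection{Hahn fields and residue fields}
For a divisible ordered abelian group $\Gamma$, let $\HH=\R((t^\Gamma))$ be the
field of series with well-ordered support. Every formal power series can be
evaluated at infinitesimal elements of $\HH$. We need the following known
facts.

(H1) The field $\HH$ is a model. A field embedding over $\R$ of a model into
$\HH$ is elementary if it commutes with convergent series at infinitesimal
arguments \cite{DMM}. We call such embeddings \emph{analytic}. After enlarging
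$\Gamma$, an analytic embedding extends to any larger model. Indeed, the order
of $\HH$ is as saturated as that of $\Gamma$ \cite{Al}, and by o-minimality the
type of an element over a model is determined by its cut.

(H2) Let $O$ be a convex subring of a model, with maximal ideal $\fm$. Every
submodel contained in $O$ extends to one that maps isomorphically onto $O/\fm$.
Thus $O/\fm$ is a model, and the residue map commutes with convergent series. If
$\bar y$ is a basis of $\gen{\bar y}\subset O/\fm$ and $y$ is any lift of it,
then $\gen y$ lies in $O$ and maps isomorphically onto $\gen{\bar y}$. See
\cite{DL}.

(H3) Each additive map $\lambda\colon\Gamma\to\R$ defines a derivation
$\sum a_\gamma t^\gamma\mapsto\sum\lambda(\gamma)a_\gamma t^\gamma$ of $\HH$. Let
$\mathfrak D$ be the $\HH$-span of these derivations. Their common kernel is
$\R$. They obey the chain rule for all formal series at infinitesimal arguments,
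and hence, by Lemma~\ref{lem:chart}, for subanalytic germs. If $z_1,\dots,z_r$
have $\Q$-linearly independent valuations, then $D\mapsto(Dz_1,\dots,Dz_r)$ maps
$\mathfrak D$ onto $\HH^r$. To see this, choose maps $\lambda_j$ dual to the
valuations; the matrix $(D_jz_i/z_i)$ is then infinitely close to $1$.

\subsection{Formal points}
Fix an amplitude $G$. In this section $\xi\in\Rs^d$ denotes its chart, regarded
as a point, and $u$ denotes the variable. Let $\cA$ consist of the coordinates
$u_i$ and the real and imaginary parts of all derivatives of the entries of $G$.
For $g\in\cA$, let $\hat g$ be its Taylor series at $0$. The functions in $\cA$
are Lipschitz on the closed orthant, so they also act on residue fields of
$\Rs$.

\begin{Def}
Let $\eta$ be a point with nonnegative infinitesimal coordinates, in $\Rs$ or in
a residue field of $\Rs$. Put $K_\eta=\gen{g(\eta):g\in\cA}$. The point $\eta$
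is \emph{formal} if there is an analytic embedding $\iota\colon K_\eta\to\HH$
such that
\[
  \iota\bigl(g(\eta)\bigr)=\hat g(\iota\eta)\qquad\text{for all }g\in\cA .
\]
\end{Def}

\begin{Prop}\label{prop:formal}
The point $\xi$ is formal.
\end{Prop}

The proof takes the rest of this section. We begin with two properties of a
formal point $\eta$.

First, \emph{$K_\eta$ is finitely generated}. Indeed, $\gen\eta$ is isomorphic to
a subfield of $\Rs$, so the formal part of Lemma~\ref{lem:holonomic} applies to
it. It shows that the values $\hat g(\iota\eta)$ span a finite-dimensional space
over $\gen{\iota\eta}$.

Second, \emph{the value group of $K_\eta$ has rational rank at most $d$}. Indeed,
a derivation from $\mathfrak D$ that kills $\iota\eta$ kills $\iota K_\eta$, and
we apply the last assertion of (H3).

\subsection{Relations are nondegenerate}
The following lemma of Ax--Schanuel type \cite{Ax,BCFN} is purely algebraic. It
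is proved in Appendix~\ref{app:ax}.

\begin{Lem}\label{lem:ax}
Let $F=K[i]$, with the derivations $\partial_1,\dots,\partial_e$ given by a
basis of $K$. Let $R$ be a differential domain generated over $F$ by the
components of a solution of an integrable system. Let $\phi\colon R\to F$ be a
homomorphism of $F$-algebras, with kernel $\fp$. Put
$\Delta=\{\delta\in\sum F\partial_i:\delta\fp\subset\fp\}$. Assume that\textup:
\begin{enumerate}
\item if $a\in\Frac R$ and $da$ or $da/a$ has coefficients in $F$, then
$a\in F$\textup;
\item $\fp$ contains no nonzero differential ideal\textup;
\item the common kernel of $\Delta$ in $F$ is $\C$.
\end{enumerate}
Then the map $\fp/\fp^2\to F^e$,
$h\mapsto(\phi(\partial_1h),\dots,\phi(\partial_eh))$, is injective.
\end{Lem}

\subsection{Lifting a formal point}

\begin{Lem}\label{lem:lift}
Let $O\subset\Rs$ be a convex subring such that the residue $\bar\xi$ of $\xi$
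is formal. Then there are finite tuples $\mathbf y\subset\mathbf g\subset\cA$, a
subanalytic map $\zeta$, and a formal point $\eta\in\Rs^d$ such that\textup:
\begin{enumerate}
\item $K_\eta$ and $\gen{\mathbf y(\xi)}$ lie in $O$ and map isomorphically onto
$K_{\bar\xi}$\textup;
\item the number $\rho=|\mathbf g(\xi)-\zeta(\mathbf y(\xi))|$ lies in $\fm$,
and $|\xi-\eta|\in O\rho$.
\end{enumerate}
\end{Lem}

\begin{proof}
1. Choose $\mathbf y\subset\cA$ so that $\bar y=\mathbf y(\bar\xi)$ is a basis of
$K_{\bar\xi}$. For each $g\in\cA$ write $g(\bar\xi)=\zeta_g(\bar y)$ with
$\zeta_g$ subanalytic. Let $\pi$ be the tuple of the $\zeta_g$ for the
coordinates $g=u_i$. Put $y^0=\mathbf y(\xi)$. By (H2), the field $K'=\gen{y^0}$
lies in $O$, and we identify it with $K_{\bar\xi}$.

The point $\pi(y^0)$ is congruent to $\xi$ modulo $\fm$, and its nonzero
coordinates are units of $O$. For a surviving pair, the values of
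$\Lambda_j-\Lambda_k$ at these two points are therefore congruent. So
Proposition~\ref{prop:amp}(2) applies to $\pi(y^0)$. Let $R$ be the $F'$-algebra
generated by the germs $g\circ\pi$, $g\in\cA$. Then $S^{-1}$ embeds $R$ in
$\hO'$, and sends $g\circ\pi$ to $\hat g\circ\pi$. By
Lemma~\ref{lem:holonomic}, $R$ is generated by a solution of an integrable
system.

Every point $y\equiv y^0\pmod\fm$ lies in the same subanalytic sets as $y^0$. So
the germs in $R$ can be evaluated at $y$. Their values lie in $O$, and the
residues do not depend on $y$. This defines a homomorphism
$\phi\colon R\to F'$. Its kernel $\fp$ is generated by the real germs
\[
  h_g=g\circ\pi-\zeta_g,\qquad g\in\cA .
\]

2. We check the assumptions of Lemma~\ref{lem:ax}. The first follows from
Lemma~\ref{lem:prim}. Let $\iota$ be the embedding that makes $\bar\xi$ formal.
For $h\in R$ and a fine chart $v$ of $K'$, the element $\iota\phi(h)$ is the
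value at $\iota v$ of the series $S^{-1}h$. If $h\ne0$, then some derivative of
$v^NS^{-1}h$, for large $N$, is a power series with nonzero constant term. Its
value at $\iota v$ is nonzero. This proves the second assumption.

The space $\Delta$ consists of the $\sum a_i\partial_i$ with
$\sum a_i\phi(\partial_ih)=0$ for all $h\in\fp$. For $D\in\mathfrak D$ and
$h\in\fp$, the chain rule gives
\[
  0=D\iota\phi(h)=\sum_i\iota\phi(\partial_ih)\,D\iota\bar y_i .
\]
So $D\circ\iota$ lies in $\Delta\otimes\HH[i]$. If $a\in F'$ is killed by
$\Delta$, then $\iota a$ is killed by $\mathfrak D$, and $a\in\C$. This is the
third assumption.

3. Choose among the $h_g$ a basis $h=(h_1,\dots,h_c)$ of $\fp/\fp^2$. By
Nakayama's lemma, there is $r\in1+\fp$ with
\begin{equation}\label{nak}
  r\fp\subset(h_1,\dots,h_c).
\end{equation}
Let $\mathbf g$ consist of $\mathbf y$, the coordinates, and the functions $g$
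occurring in $h$. Put $\zeta=(\zeta_g)_{g\in\mathbf g}$. Then $\rho\in\fm$ and
$|\xi-\pi(y^0)|\le\rho$. Since the functions $g$ are Lipschitz, we have
$|h(y^0)|\in O\rho$.

By Lemma~\ref{lem:ax}, the Jacobian matrix $B$ of $h$ at $y^0$, taken with
respect to $c$ suitable coordinates, is invertible over $O$. Keep the other
coordinates fixed. The derivative of the map $y\mapsto y-B^{-1}h(y)$ has entries
in $\fm$ at all points congruent to $y^0$. This map is thus a contraction of the
closed ball of radius $2|B^{-1}h(y^0)|$ around $y^0$. By transfer, there is a
point $y$ with $h(y)=0$ and $|y-y^0|\in O\rho$.

4. Put $\eta=\pi(y)$. The derivatives of $\pi$ take values in $O$ on the ball,
so $|\xi-\eta|\in O\rho$. Since $r(y)\ne0$, formula \eqref{nak} shows that
$g(\eta)=\zeta_g(y)$ for \emph{all} $g\in\cA$. Hence $K_\eta=\gen y$. The residue
map is an isomorphism $K_\eta\to K_{\bar\xi}$ taking $g(\eta)$ to $g(\bar\xi)$,
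so $\eta$ is formal.
\end{proof}

\subsection{The next scale}

\begin{Lem}\label{lem:next}
Let $\eta\in\Rs^d$ be formal. Let $\rho>0$ be smaller than all positive elements
of $K_\eta$, and assume that $|\xi-\eta|\le\sqrt\rho$. Put
$O'=\{a\in\Rs:|a|\le\rho^{-k}\text{ for some }k\in\N\}$. Then the residue of
$\xi$ in $\Bbbk=O'/\fm'$ is formal.
\end{Lem}

\begin{proof}
The standard part of $\log|a|/\log\rho$ defines a valuation $\nu$ on $\Bbbk$. Its
value group is $\R$, its valuation ring is convex, and $r\mapsto\rho^r$ is a
cross-section. The field $K_\eta$ embeds in the valuation ring. By (H2) it
extends to a submodel $C$ that represents the residue field of $\nu$. By
Kaplansky's theorem \cite{Kap}, $\Bbbk$ embeds over $C$, as a valued field, in
$C((\rho^\R))$. By (H1), the embedding that makes $\eta$ formal extends to an
analytic embedding $C\to\R((t^\Gamma))$. Composing the two, we get
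\[
  \iota\colon\Bbbk\to\R((t^\Gamma))((\rho^\R))=\R((t^{\R\times\Gamma})),
\]
where $\R\times\Gamma$ is ordered lexicographically.

Let $g\in\cA$, and let $z=\bar\xi-\eta\in\Bbbk^d$, so that $\nu(z)>0$. The value
group of $\nu$ is archimedean. Hence Taylor's formula gives the $\nu$-convergent
expansion $g(\bar\xi)=\sum\partial^\alpha g(\eta)z^\alpha/\alpha!$. Since $\eta$
is formal,
\[
  \iota\bigl(g(\bar\xi)\bigr)
  =\sum_\alpha\partial^\alpha\hat g(\iota\eta)\,\frac{(\iota z)^\alpha}{\alpha!}
  =\hat g(\iota\bar\xi).
\]
The same computation applies to a convergent series at any infinitesimal point
of $\Bbbk$, written as $a+z$ with $a$ in $C$ and $\nu(z)>0$. So $\iota$ is
analytic.
\end{proof}

\subsection{Demonstration of Proposition~\ref{prop:formal}}
Consider the convex rings $O$ for which $\bar\xi$ is formal. The ring of finite
numbers is one of them, with $\bar\xi=0$. The rational rank of the value group of
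$K_{\bar\xi}$ is at most $d$. Choose $O$ that maximizes it, and apply
Lemma~\ref{lem:lift}.

Suppose that $\rho\ne0$. Since $\rho\in\fm$, the assumptions of
Lemma~\ref{lem:next} hold. Thus the residue $\bar\xi'$ for the ring
$O'\supset O$ is formal. The field $K_{\bar\xi'}$ contains a copy of
$\gen{\mathbf y(\xi)}\simeq K_{\bar\xi}$. By the formula for $\rho$, it also
contains the residue of $\rho$. This residue is positive and smaller than all
positive elements of that copy. So the rank has increased, which is impossible.
Hence $\rho=0$, and $\xi=\eta$ is formal.\qed

\section{Demonstration of the main theorems}\label{sec:proof}

\subsection{The structure $\RPV$}

\begin{OtherThm}[Lion \cite{Li}]\label{thm:lion}
For each $m$, let $\mathfrak F_m$ be an algebra of real analytic functions on
$\R^m$ that contains the polynomials. Assume that the family is closed under
partial derivatives, affine substitutions, and inversion of functions without
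zeros. If every map $\R^m\to\R^m$ with components in $\mathfrak F_m$ has
finitely many nondegenerate zeros, then the family generates an o-minimal
structure.
\end{OtherThm}

Consider the algebra generated by the following functions on $\R^m$:
\begin{itemize}
\item the analytic functions definable in $\Rae$;
\item the functions $g\circ\kappa$, where $g$ is the real or imaginary part of a
derivative of an entry of any amplitude, with domain $U$, and
$\kappa\colon\R^m\to U$ is analytic and definable in $\Rae$.
\end{itemize}
Let $\mathfrak F_m$ be its localization at the functions without zeros. These
algebras have the closure properties of Theorem~\ref{thm:lion}. Let $\RPV$ be the
structure they generate.

By analytic cell decomposition \cite{DM}, every set definable in $\Rae$ is a
finite union of images of definable analytic maps on spaces $\R^m$. Hence $\RPV$
expands $\Rae$, and it defines every amplitude on its domain.

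\begin{Prop}\label{prop:omin}
The structure $\RPV$ is o-minimal.
\end{Prop}

\begin{proof}
Suppose that $f\in\mathfrak F_m^m$ has infinitely many nondegenerate zeros. Then
it has a nondegenerate zero $x\in\Rs^m\smallsetminus\R^m$. We may clear the
denominators of $f$.

1. Let $E$ be the field of values at $x$ of functions definable in $\Rae$.
Choose a subtuple $y$ of $x$ that is a basis of $E$ in the sense of $\Rae$. The
elements of $E$ are then germs of definable functions of $y$, and $E$ carries
the derivations $\partial/\partial y_i$.

Let $K\subset E$ be a finitely generated field containing $x$ and the points
$\kappa(x)$ for all terms $g\circ\kappa$ of $f$. By
Proposition~\ref{prop:amp}(1), each such $g$ gives a non-oscillating germ over
$K$ when $\kappa(x)$ is substituted. These germs and their derivatives span a
finite-dimensional space over $F$. A basis of this space is a solution $G\Phi c$
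of a system over $F$, where $G$ is the amplitude in a chart $u$. The vector
$S^{-1}(G\Phi c)=\widehat G\Phi c$ has frequency zero. Hence $c$ involves only
the blocks for which $\Im\Lambda_j$ is finite, and the real and imaginary parts
of $\Phi c$ lie in $E$. We obtain an identity of functions of $y$,
\begin{equation}\label{poly}
  f(x)=P\bigl(a,\mathbf g(u)\bigr),
\end{equation}
valid on a definable open set containing the point $y$. Here $P$ is a real
polynomial map, $a$ is a tuple in $E$, and $\mathbf g$ consists of the real and
imaginary parts of the entries of $G$.

2. By Proposition~\ref{prop:formal} and (H1), there is an analytic embedding
$\Rs\to\HH$ that takes $\mathbf g(u)$ to the value of its Taylor series. We treat
it as an inclusion. Every $D\in\mathfrak D$ then obeys the chain rule for
$\mathbf g$ at $u$, and for subanalytic germs.

Every element of $E$ is obtained from $y$ by finitely many applications of
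subanalytic functions, $\exp$ and $\log$ \cite{DMM}. Choose such expressions for
$a$, $u$ and $\log u_1$. Let $L$ be the $\Q$-span of $\log u_1$ and of all
arguments of $\exp$ and values of $\log$ in them. Suppose that
$D\in\mathfrak D$ satisfies
\begin{equation}\label{exp}
  De^\ell=e^\ell D\ell\qquad\text{for all }\ell\in L .
\end{equation}
By induction on the expressions, $D$ then agrees with
$\sum(Dy_i)\,\partial/\partial y_i$ on $a$, $u$, $L$ and $e^L$.

3. Let $\ell_1,\dots,\ell_r$ be a basis of $L$ modulo its finite elements. For
finite $\ell$, equation \eqref{exp} holds automatically, since $\exp$ is
subanalytic on bounded intervals. So \eqref{exp} amounts to $r$ linear
conditions on $D$.

The space $L$ contains the infinite element $\log u_1$, and it meets finitely
many archimedean classes. Let $\ell_0>0$ be an infinite element of $L$ of the
smallest class. Then $\log\ell_0$ is infinite, but negligible compared with every
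infinite element of $L$. It follows that the $r+1$ elements
$\ell_0,e^{\ell_1},\dots,e^{\ell_r}$ have $\Q$-linearly independent valuations.
By (H3), some $D\in\mathfrak D$ satisfies \eqref{exp} and does not kill all of
them. By step 2, $Dy\ne0$.

4. Apply $D$ to the equality $P(a,\mathbf g(u))=0$, and use \eqref{poly}. We get
\[
  \frac{\partial f}{\partial x}(x)\cdot\sum_i\frac{\partial x}{\partial y_i}\,Dy_i=0 .
\]
The vector $\sum_i(\partial x/\partial y_i)\,Dy_i$ is nonzero, because $y$ is a
subtuple of $x$. So the zero $x$ is degenerate. This contradiction and
Theorem~\ref{thm:lion} prove the proposition.
\end{proof}

\subsection{Demonstration of Theorem~\ref{thm:main}}\label{sec:main}
Let $\xi\in M$ be a point with coordinates in $\Rs$, and put $K=\gen\xi$. The
system \eqref{ls} restricts to a system over $F$. Take its normal form in a chart
$u$ such that $\xi=\pi(u)$ and $\pi$ maps the orthant into $M$. Let $G$ be the
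amplitude and $U$ its domain. On the orthant, $Y\circ\pi=G\Phi C$ with a constant
matrix $C$.

There is a subanalytic set $B\ni\xi$ on which $\pi$ has a subanalytic right
inverse $u(x)$, taking $\xi$ to the point $u$. The set $V=\{x\in B:u(x)\in U\}$
is a piece containing $\xi$. Let $\Theta$ be the diagonal matrix with the entry
$\Im\Lambda_j$ throughout the $j$th block. Its entries are phases, and
$\Phi e^{-i\Theta}$ is definable in $\Rae$. So \eqref{fact} holds on $V$ with
$A=G\Phi e^{-i\Theta}$.

Every point of $M$ over $\Rs$ lies in one of these pieces. By the choice of
$\Rs$, finitely many of them cover $M$. Together with
Proposition~\ref{prop:omin}, this proves the theorem.\qed

\begin{Rem}\label{rem:arcs}
Along any subanalytic arc in the orthant, $G$ and $G^{-1}$ have asymptotic
Puiseux expansions. The formal exponents on the arc are therefore the
restrictions of the $\Lambda_j$, up to bounded terms and rational multiples of
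$\log s$. This is the description of the phases given after
Theorem~\ref{thm:main}.
\end{Rem}

\subsection{Demonstration of Theorem~\ref{thm:bezout} and
Corollary~\ref{cor:triangle}}
It is enough to count components in each piece $V$. Put
$\theta=(\theta_1,\dots,\theta_n)$ and $T=T(X_\lambda)$. The sets
$\theta(X_\lambda\cap V)\subset\R^n$ form a definable family of dimension at most
$e$, and each lies in a cube with side $T$. By the Vitushkin--Ivanov entropy
bound \cite{YC}, such a set meets at most $N_1(1+T)^e$ unit cubes $k+[0,1]^n$,
$k\in\Z^n$, where $N_1$ does not depend on $\lambda$.

On the preimage of one cube we have $e^{i\theta_j}=c_j\,e^{i(\theta_j-k_j)}$,
with a constant $c_j$ and $0\le\theta_j-k_j\le1$. Regard $\lambda$, $k$, $c$ and
the coefficients of the polynomials as independent parameters. The corresponding
parts of the zero set then belong to one family definable in $\RPV$. So each of
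them has a uniformly bounded number of components. This proves
Theorem~\ref{thm:bezout}.

For the corollary, let $f$ be the function in question; we may assume that it is
not constant. Subtracting a small constant does not decrease the number of its
zeros inside $\Delta$, so we may also assume that $f\ne0$ on $\partial\Delta$.
The cells divide $\partial\Delta$ into a bounded number of segments and points.
On each of them, our branch of $Y$ differs from a fixed solution on the cell by a
constant factor, which does not affect the degree of $f$. Apply
Theorem~\ref{thm:bezout} to the family of all segments in a cell. It shows that
the set $\{\Im f=0\}\subset\partial\Delta$ has at most
$N_2(1+T(\partial\Delta))$ components. Between consecutive components, $\arg f$
changes by at most $\pi$; this is Petrov's observation, as used in \cite{NY}. The
argument principle completes the proof.\qed

\subsection{Demonstration of Theorem~\ref{thm:spec}}
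Clearly (2) implies (1). Suppose that (3) fails on some arc. By the
Hukuhara--Turrittin theorem, some solution has a component asymptotic to
$c\,e^{q}s^\beta\log^ls$ with a non-real exponent. Its real part has infinitely
many isolated zeros, so (1) fails.

Assume (3), and consider one of the orthants of \S\ref{sec:main}. Apply
Remark~\ref{rem:arcs} to the arcs on which $u_i\to0$ and the other coordinates
are fixed. We see that $\Im\beta_{ji}=0$ and that $\Im q_j\in\R\{u\}[1/u]$ has no
pole along $u_i=0$. So all phases in \eqref{fact} are bounded, and (2) follows.

Finally, let $y=Yc$. On a piece $V$, the components of $A^{-1}y$ are
$e^{i\theta_j}(Cc)_j$. If on every piece $\theta_j$ is bounded whenever
$(Cc)_j\ne0$, then $y$ is definable in $\RPV$. Otherwise, for some such $j$, the
set $\theta_j(V)$ contains a half-line. Then $y$ and $\RPV$ define the
intersection of this half-line with $2\pi\Z$, and hence they define $\Z$.\qed

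\appendix

\section{Continuation of sectorial solutions}\label{app:frames}

We prove Lemma~\ref{lem:frames}. The classical splitting of Stokes data on a
sector of opening $\pi$ is applied at each level, along a compact family of
segments in the torus.

\subsection{Levels and segments}
Let $m^1<\dots<m^p$ be the distinct vectors $m_{jk}$, and put $m^0=0$. A pair has
\emph{level} $\nu$ if $m_{jk}=m^\nu$. Let $\cU^{>\nu}\subset\cU$ consist of the
matrices whose off-diagonal blocks have level greater than $\nu$. By
\S\ref{sec:stokes}, it is a normal subgroup. The quotient
$\cU^\nu=\cU^{>\nu-1}/\cU^{>\nu}$ is identified with the matrices supported on
level $\nu$.

Choose $\delta\in(0,\pi/2)$ so that $\Re(c_{jk}e^{-i\tau})\ne0$ at the ends of
$I=[\delta-\pi/2,\delta+\pi/2]$ for all pairs. A \emph{$\nu$-segment} is a path
$\f^0+\tau w$, $\tau\in I$, in the torus. Here $\f^0$ vanishes on $\supp m^\nu$,
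the vector $w\in\R_{\ge0}^d$ vanishes outside $\supp m^\nu$, and
$\gen{m^\nu,w}=1$. The $\nu$-segments form a compact family. Two distinct ones
meet only at $\tau=0$, and only if they have the same $\f^0$. Let $\Sigma_\nu$ be
their union, and let $\Sigma_0$ be the whole torus. Since $m^{\nu-1}\le m^\nu$,
we have $\Sigma_\nu\subset\Sigma_{\nu-1}$.

\subsection{Construction of the sections}
We construct compatible sections of $\cG/\cU^{>\nu}$ over $\Sigma_\nu$. For
$\nu=0$ the quotient has exactly one section. Given the section for $\nu-1$, its
lifts form a torsor under $\cU^\nu$ over $\Sigma_\nu$.

This torsor has exactly one section over each $\nu$-segment. Indeed, a pair of
level $\nu$ decays on a subinterval of $I$ containing exactly one end of $I$.
Call the pair \emph{left} or \emph{right} accordingly. Every off-diagonal block
of a section of $\cU^\nu$ over $I$ vanishes at one end, and hence everywhere.
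This gives uniqueness.

For existence, let $G_1$ and $G_2$ be sections over intervals $[a,\tau_0]$ and
$[\tau_0,b]$. Among the pairs decaying at $\tau_0$, the left ones and the right
ones form transitive classes. So at $\tau_0$ we can write
$G_2=G_1J_{\mathrm l}J_{\mathrm r}$. The factor $J_{\mathrm l}$ continues as a
section of $\cU^\nu$ to the left end of $I$, and $J_{\mathrm r}$ to the right
end. Then $G_1J_{\mathrm l}$ and $G_2J_{\mathrm r}^{-1}$ glue to a section over
$[a,b]$. Finitely many such steps give a section over $I$.

A section over a segment extends to a neighborhood of it. By uniqueness, the
extension agrees with the sections over all nearby segments. In particular, the
germ at $\f^0$ is locally constant in $w$, and so it does not depend on $w$. The
sections over the segments therefore glue to a section over $\Sigma_\nu$.

Let $G_+$ be the germ at $\f=0$ of the section obtained for $\nu=p$.

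\subsection{Restriction to arcs}
By compactness, the section over $\Sigma_\nu$ is represented by finitely many
sections of $\cG$ on polysectors of radius $2\e$. On overlaps, these
representatives and their derivatives differ by
$O(\exp(-c|u^{-m^{\nu+1}}|))$. For $\nu=p$ they coincide.

Let $\gamma$ be an arc as in Lemma~\ref{lem:frames}. Let $w_i$ be the order of
$\gamma_i$ at $s=0$, and put $w_i=0$ if $\gamma_i\equiv0$. For small complex $s$,
the point $\gamma(s)$ lies in a narrow polysector around the direction
$w\arg s$, or in one of its faces. Given $k\ge0$, let $\nu$ be the largest index
with $\gen{m^\nu,w}\le k$. If $k\arg s\in[0,\pi/2]$, then $w\arg s\in\Sigma_\nu$.
For $k=0$ this holds on the whole circle, because $w$ then vanishes on
$\supp m^\nu$. On $\gamma$, the representatives and their derivatives differ by
sections of $\cS^{k+1}$. This is the required $[0,\pi/2]$-regularity.

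To obtain $G_-$, repeat the construction with $\delta\in(-\pi/2,0)$.\qed

\section{Nondegeneracy of relations between solutions}\label{app:ax}

We prove Lemma~\ref{lem:ax}. For Picard--Vessiot theory with several
derivations, see \cite[Appendix D]{vdPS}.

\subsection{Reduction to the Galois group}
By assumption (1), the constants of $\Frac R$ are $\C$. So $R$ embeds in the
Picard--Vessiot ring of the system. Since $F$ is algebraically closed, the Galois
group $\mathsf G$ is connected. Moreover, after a gauge transformation over $F$,
the fundamental solution $Y$ is a generic point of $\mathsf G$ over $F$, and
$\Omega$ takes values in $\fg\otimes F$, where $\fg$ is the Lie algebra of
$\mathsf G$. The ring $R=F[Yc]$, with $c\in\C^n$, is then the coordinate ring
over $F$ of the closure of the orbit $\mathsf Gc$.

The boundary of this orbit is $\mathsf G$-invariant, so its ideal is a nonzero
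differential ideal. By assumption (2), $\phi(Yc)$ lies in the orbit. After a
further gauge transformation from $\mathsf G(F)$, we have $\phi(Yc)=c$.

Let $\mathsf T\subset\mathsf G$ be the stabilizer of $c$, with Lie algebra $\ft$.
The dual of $\fp/\fp^2$ is $\fg c\otimes F$. The transpose of the map in the
lemma is $D\mapsto\Omega(D)c$, for $D\in\sum F\partial_i$. We must show that this
transpose is surjective. Its kernel is $\Delta$; that is,
$\Omega(\delta)\in\ft\otimes F$ exactly when $\delta\in\Delta$.

\subsection{A Lie subalgebra}
The space $\Delta$ is closed under brackets, so it has a commuting basis. By
assumption (3), the constants of $(F,\Delta)$ are $\C$. Hence there is an
extension $E$ of $(F,\Delta)$ with constants $\C$, and a matrix
$\tau\in\mathsf T(E)$, such that $\delta\tau=\Omega(\delta)\tau$ for all
$\delta\in\Delta$.

Let $\cD_E$ be the $E$-space of all derivations of $E$ whose restrictions to $F$
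lie in $\sum E\partial_i$. It is closed under brackets and contains $\Delta$. For
$D\in\cD_E$ put
\[
  \omega(D)=\tau^{-1}\Omega(D)\tau-\tau^{-1}D\tau\in\fg\otimes E .
\]
This is a gauge transform of $\Omega$, so it is flat:
\begin{equation}\label{flat}
  D_1\omega(D_2)-D_2\omega(D_1)-\omega([D_1,D_2])=[\omega(D_1),\omega(D_2)].
\end{equation}
Since $\omega$ vanishes on $\Delta$, we have $\delta\omega(D)=\omega([\delta,D])$
for $\delta\in\Delta$. So the image of $\omega$ is stable under $\Delta$. It
therefore equals $\fh\otimes E$ for a complex subspace $\fh\subset\fg$. By
\eqref{flat}, $\fh$ is a Lie subalgebra.

Let $\mathsf H\subset\mathsf G$ be the smallest algebraic subgroup whose Lie
algebra contains $\fh$. If $D$ is an $F$-linear derivation of $E$, then
$\tau^{-1}D\tau\in\fh\otimes E$. So all such derivations kill the point
$\tau\mathsf H\in(\mathsf G/\mathsf H)(E)$. This point is thus defined over $F$,
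and $\tau\in b\,\mathsf H(E)$ for some $b\in\mathsf G(F)$. The gauge transform of
$\Omega$ by $b$ takes values in the Lie algebra of $\mathsf H$. Hence the Galois
group is conjugate to a subgroup of $\mathsf H$, and $\mathsf H=\mathsf G$. By
Chevalley's theorem \cite[Corollary 7.9]{Bo},
\begin{equation}\label{chev}
  [\fg,\fg]=[\fh,\fh]\subset\fh .
\end{equation}

\subsection{The abelian quotient}
The connected commutative group $\mathsf G/[\mathsf G,\mathsf G]\mathsf T$ is
trivial. Otherwise it has a nontrivial additive or multiplicative character
$\chi$. This character is a nonconstant function on the orbit
$\mathsf G/\mathsf T$, so $a=\chi(Y)$ lies in $\Frac R\smallsetminus F$. But $da$
or $da/a$ equals $d\chi(\Omega)$, contrary to assumption (1).

Together with \eqref{chev}, this gives $\fg=\fh+\ft$, and so $\fh c=\fg c$. Since
$\tau c=c$, we have $\Omega(D)c=\tau\,\omega(D)c$ for all $D\in\cD_E$. These
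vectors fill the space $\tau(\fg c\otimes E)=\fg c\otimes E$. Hence the vectors
$\Omega(\partial_i)c$ span $\fg c\otimes F$.\qed

\end{document}
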